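\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The scattering norm near the minimal mass\\ for the mass critical NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Solutions of the mass critical nonlinear Schr\"odinger (NLS) equation in $\R^N$
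$$
i\partial_t u+\Delta u+|u|^{\frac4N}u=0
$$
scatter when $\|u\|_{L^2}^2\leq\|Q\|_{L^2}^2-\eta$, where $Q$ is the ground state and $\eta>0$. For $1\leq N\leq15$, we prove that the supremum of $\iint|u|^{2+4/N}$ over all these solutions equals $\frac{\pi(N+2)}{4}\|Q\|_{L^2}^2\|xQ\|_{L^2}\,\eta^{-1/2}+o(1)$, as $\eta\to0$. For $N\leq4$ we also characterize the extremizing sequences.
\end{abstract}

\section{Introduction}
This paper is concerned with the initial value problem (IVP) for the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{PVI}
\begin{cases}
i\partial_t u+\Delta u+|u|^{\frac4N}u=0,\quad x\in\R^N,\ t\in\R,\\
u(0)=u_0\in L^2(\R^N),
\end{cases}
\end{equation}
where $N\geq1$. For $N=2$ it describes the self-focusing of a light beam in a Kerr medium. The mass $M[u]=\int|u|^2\,dx$ is conserved by the flow and is invariant under scaling. By Cazenave-Weissler \cite{CW90}, each $u_0$ generates a unique maximal solution in $C(I;L^2)\cap L^{2+4/N}_{loc}(I;L^{2+4/N})$. It is global and scatters in both time directions exactly when
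$$
S[u]=\int_I\int|u(t,x)|^{2+\frac4N}\,dx\,dt
$$
is finite.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q-Q^{1+4/N}=0$, which is unique by Kwong \cite{Kw89}. The symmetries of \eqref{PVI}, including the pseudo-conformal one, act on the data through the group $\cG$ of unitary maps
\begin{equation}\label{group}
(gv)(x)=\lambda^{-N/2}e^{i\gamma+i\xi\cdot(x-z)+ib|y|^2/4}\,v(y),\qquad y=\frac{x-z}{\lambda},
\end{equation}
where $\gamma,b\in\R$, $z,\xi\in\R^N$ and $\lambda>0$. We denote the distance to the orbit of $Q$ by
$$
d(v)=\inf_{g\in\cG}\|v-gQ\|_{L^2}.
$$
Weinstein \cite{We83} proved that $H^1$ solutions with $M[u]<M[Q]$ are global, and Merle \cite{Me93} classified the $H^1$ blow-up solutions with $M[u]=M[Q]$. Both results are now known in $L^2$. After the radial case was treated by Killip-Tao-Visan \cite{KTV09} and Killip-Visan-Zhang \cite{KVZ08}, Dodson \cite{Do15} showed that $S[u]<\infty$ whenever $M[u]<M[Q]$ (see Wang \cite{Wa26} for a recent new approach to the global theory). For $N\leq15$, Dodson \cite{Do24,Do23} also proved that the only solutions with $M[u]=M[Q]$ and $S[u]=\infty$ are the solitons and their pseudo-conformal images (see Ma-Miao-Zheng \cite{MMZ26} for the Hartree equation). The best constant in the scattering theorem,
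$$
\cS(\eta)=\sup\left\{S[u]\,:\,M[u]\leq M[Q]-\eta\right\},\qquad 0<\eta<M[Q],
$$
is finite and tends to infinity as $\eta\to0$. The proof in \cite{Do15} argues by compactness and gives no rate.

At the other end of the range, that of small mass, the expansion of this supremum was obtained by Duyckaerts-Merle-Roudenko \cite{DMR11}. For the energy critical wave equation and the radial energy critical NLS equation, Duyckaerts-Merle \cite{DM09} proved that the corresponding supremum diverges logarithmically at the threshold. Their analysis uses an exponential instability of the ground state, together with a conserved energy which controls the critical norm near the ground state. Neither is available for \eqref{PVI}, since $L^2$ data have no energy and the linearized flow grows only polynomially. To the best of our knowledge, the behavior of $\cS(\eta)$ as $\eta\to0$ has not been determined in any dimension.

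Our main result gives this behavior, with the exact constant and an error that tends to zero. Set
$$
\kappa_N=\frac{\pi(N+2)}{4}\,\|Q\|_{L^2}^2\,\|xQ\|_{L^2}.
$$
\begin{thm}\label{Thm1}
Let $1\leq N\leq15$. Then
$$
\lim_{\eta\downarrow0}\left(\cS(\eta)-\frac{\kappa_N}{\sqrt\eta}\right)=0.
$$
\end{thm}
No symmetry, decay or regularity is imposed on the data. In dimension one $Q$ is explicit and $\kappa_1=2^{-11/2}3^{7/4}\pi^{7/2}$. The condition $N\leq15$ is needed only to quote the classification in \cite{Do24,Do23}. For $N\geq16$ we prove the lower bound, but we obtain the upper bound only for solutions that remain close to the orbit of $Q$ (see Proposition \ref{Life}).

The upper bound improves for solutions which stay away from the orbit.
\begin{thm}\label{Thm2}
Let $1\leq N\leq15$. There exist $c_*,C>0$ such that every maximal solution of \eqref{PVI} with $\eta=M[Q]-M[u]\geq0$ satisfies
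$$
S[u]\leq\kappa_N\Big(\eta+c_*\inf_t d(u(t))^2\Big)^{-1/2}+C.
$$
\end{thm}

In low dimensions we can read from the initial data which solutions saturate the bound.
\begin{thm}\label{Thm3}
Let $1\leq N\leq4$ and let $u_n$ be solutions of \eqref{PVI} with $0<\eta_n=M[Q]-M[u_n]\to0$. The following are equivalent.
\begin{itemize}
\item[(i)] $\sqrt{\eta_n}\,S[u_n]\to\kappa_N$;
\item[(ii)] $d(u_n(0))=o(\sqrt{\eta_n})$;
\item[(iii)] $\sup_{t\in\R}d(u_n(t))=o(\sqrt{\eta_n})$.
\end{itemize}
\end{thm}
For example, the data $\theta Q$ with $\theta\uparrow1$ satisfy $(ii)$.

Our argument has a parallel in the work of Cardoso-Farah \cite{CF24} on the minimal mass for an inhomogeneous NLS equation. There, a decaying coefficient in front of the nonlinearity plays two roles. It makes the potential energy compact, so that weak limits can be compared with the variational characterization of the ground state. It also allows a virial identity to be localized without any symmetry (see also \cite{CF22}, and Ogawa-Tsutsumi \cite{OT91} for the radial argument). Equation \eqref{PVI} has no such coefficient, but its linearization around $Q$ has one, namely $Q^{4/N}$. It plays similar roles in Lemma \ref{Vir}, where we build a virial functional that is \emph{bounded on $L^2$} and still yields a coercive estimate. It follows that the parameter $b$ in \eqref{group} obeys, in rescaled time and on average, the Riccati inequality $b'\geq b^2+4\eta/\|xQ\|_{L^2}^2$, up to lower order terms. A Sturm type argument then bounds the length of the rescaled time interval, which is proportional to $S[u]$ up to a small error.

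Several ingredients come from earlier work. Local virial estimates near $Q$ are central in Merle-Rapha\"el \cite{MR05}, and Dodson \cite{Do24,Do23} obtained one for $L^2$ solutions by truncating the solution at a frequency that grows with the length of the time interval. Our truncation is fixed, and this is what gives the sharp constant. The orthogonality conditions are those of Rapha\"el-Szeftel \cite{RS11}. The Riccati law is known formally from modulation theory, see Fibich-Papanicolaou \cite{FP99}. The solutions giving the lower bound are lens transforms (see Carles \cite{Ca02}) of profiles of the type used by Merle-Rapha\"el-Szeftel \cite{MRS13}. The conserved form in Lemma \ref{Bog} is the number of quasi-particles of Bogoliubov's theory.

The paper has four further sections. Sect.~\ref{Not} collects notation and known results. The virial estimate is proved in Sect.~\ref{SecVir}. In Sect.~\ref{SecSharp} we prove Theorems \ref{Thm1} and \ref{Thm2}, and Sect.~\ref{SecExt} contains the proof of Theorem \ref{Thm3}.

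\section{Notations and preliminary results}\label{Not}
All constants, including those implicit in $\lesssim$ and $O(\cdot)$, depend only on $N$ unless a subscript says otherwise. We write $\|\cdot\|$ for the $L^2$ norm and regard $L^2$ as a real Hilbert space, with $(u,v)=\operatorname{Re}\int u\bar v$. We also set $\langle y\rangle=(1+|y|^2)^{1/2}$ and
$$
p=1+\frac4N,\qquad f(u)=|u|^{p-1}u,\qquad\Lambda=\frac N2+y\cdot\nabla,\qquad\sigma=\frac{4}{\|yQ\|^2}.
$$
The Pohozaev identities give $\int Q^{p+1}=\frac{N+2}{2}\|Q\|^2$, so that
\begin{equation}\label{kappa}
\kappa_N=\frac{\pi}{\sqrt\sigma}\int Q^{p+1}\,dy.
\end{equation}

For $\e=\e_1+i\e_2$, with $\e_1,\e_2$ real, define
$$
V\e=Q^{p-1}(p\e_1+i\e_2),\qquad V_1\e=(y\cdot\nabla Q^{p-1})(p\e_1+i\e_2),\qquad L=-\Delta+1-V.
$$
We recall some facts from Weinstein \cite{We85}, Kwong \cite{Kw89} and Chang-Gustafson-Nakanishi-Tsai \cite{CGNT07}. The function $Q$ is Schwartz and $\partial_rQ/Q\to-1$ at infinity. The operator $L$ has no real radial function in its kernel, and there is a real radial Schwartz function $\rho$ with $L\rho=|y|^2Q$. Comparison with $|y|^3Q$ at infinity shows that $|\rho|\lesssim\langle y\rangle^3Q$. Moreover,
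\begin{equation}\label{ker}
L(iQ)=L\partial_jQ=0,\quad L\Lambda Q=-2Q,\quad L(iy_jQ)=-2i\partial_jQ,\quad L(i|y|^2Q)=-4i\Lambda Q
\end{equation}
and
\begin{equation}\label{prod}
(Q,\Lambda Q)=0,\quad(|y|^2Q,\Lambda Q)=-\|yQ\|^2,\quad(Q,\rho)=\tfrac12\|yQ\|^2,\quad(y_jQ,\partial_jQ)=-\tfrac12\|Q\|^2.
\end{equation}
We shall impose the $2N+3$ orthogonality conditions
\begin{equation}\label{orth}
(\e,iZ)=0\quad\text{for all}\quad Z\in\cZ_0=\{i|y|^2Q,\ iy_jQ,\ \rho,\ \partial_jQ,\ \Lambda Q\,:\,1\leq j\leq N\}.
\end{equation}
Let $X$ be the space of $\e\in L^2$ which satisfy \eqref{orth} and $(\e,Q)=0$. The variational characterization of $Q$ and its nondegeneracy imply (see \cite{We85})
\begin{equation}\label{coer}
(L\e,\e)\gtrsim\|\e\|_{H^1}^2\quad\text{for all}\quad\e\in X\cap H^1.
\end{equation}

The next lemma deals with the nonlinear remainder $R(\e)=f(Q+\e)-Q^p-V\e$.
\begin{lemma}\label{Taylor}
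Let $|Z|\lesssim\langle y\rangle^3Q$ and $\nu>0$. Then $|R(\e)|\leq\nu|\e|+C_\nu|\e|^p$ and
\begin{align}
|(R(\e),Z)|&\lesssim\|\e\|^2+\|\e\|_{L^{p+1}}^{p+1},\label{R1}\\
\left|(R(\e),\Lambda Q)-(V\e,\e)-\tfrac12(V_1\e,\e)\right|&\leq\nu\|\e\|^2+C_\nu\|\e\|_{L^{p+1}}^{p+1}.\label{R2}
\end{align}
\end{lemma}
\begin{proof}
Let $R_2=\frac{p-1}{2}Q^{p-2}(p\e_1^2+\e_2^2)$. Where $|\e|\leq Q/2$, Taylor's formula gives
$$
|R|\lesssim Q^{p-2}|\e|^2\lesssim|\e|^{\min\{p,2\}}\quad\text{and}\quad|\operatorname{Re}R-R_2|\lesssim Q^{p-3}|\e|^3.
$$
Elsewhere $|R|\lesssim|\e|^p$. This proves the first claim. With $\theta=\frac12\min\{1,p-1\}$, the exponential decay of $Q$ yields, in both regions,
$$
\langle y\rangle^3Q|R|\lesssim|\e|^2+|\e|^{p+1-\theta},\qquad\langle y\rangle^3Q\,|\operatorname{Re}R-R_2|\lesssim|\e|^{2+\theta}+|\e|^{p+1-\theta}.
$$
The exponents $2+\theta$ and $p+1-\theta$ belong to $(2,p+1)$, so \eqref{R1} follows. So does \eqref{R2}, because $\frac{p-1}{2}Q^{p-2}\Lambda Q=Q^{p-1}+\frac12y\cdot\nabla Q^{p-1}$.
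\end{proof}

We now state the two global results that we quote.
\begin{thm}[Dodson \cite{Do15,Do24,Do23}]\label{Dodson}
Let $u$ be a maximal solution of \eqref{PVI}. If $M[u]<M[Q]$, then $u$ is global and $S[u]<\infty$. If $N\leq15$, $M[u]=M[Q]$ and $S[u]=\infty$, then $u$ is a soliton or the pseudo-conformal image of a soliton. In particular, in that case $d(u(t))=0$ for all $t$ in its lifespan.
\end{thm}
The second one is the nonlinear profile decomposition, see Keraani \cite{Ke06}, B\'egout-Vargas \cite{BV07} and Tao-Visan-Zhang \cite{TVZ08}.
\begin{thm}\label{Profile}
Let $u_n$ be maximal solutions of \eqref{PVI} with $M[u_n]\to M_0$. Along a subsequence, there are maximal solutions $U^j$, times $t_n^j$ in the lifespan of $U^j$ and $g_n^j\in\cG$ such that $\sum_jM[U^j]\leq M_0$ and
\begin{itemize}
\item[(i)] if $S[U^j]<\infty$ for all $j$, then $\limsup_nS[u_n]<\infty$;
\item[(ii)] if $M[U^j]=M_0$ for some $j$, then $\|u_n(0)-g_n^jU^j(t_n^j)\|\to0$.
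\end{itemize}
\end{thm}
Together they show that a solution with large $S[u]$ is close to the orbit of $Q$ at every time.
\begin{coro}\label{Away}
Let $N\leq15$ and $\alpha>0$. If $M[u]\leq M[Q]$ and $d(u(t_0))\geq\alpha$ for some $t_0$, then $S[u]\leq C_\alpha$.
\end{coro}
\begin{proof}
Otherwise, after time translations, there are solutions with $M[u_n]\to M_0\leq M[Q]$, $d(u_n(0))\geq\alpha$ and $S[u_n]\to\infty$. By Theorem \ref{Profile}-$(i)$, some profile has $S[U^j]=\infty$. Theorem \ref{Dodson} gives $M[U^j]=M_0=M[Q]$ and $d(U^j(t_n^j))=0$. Then $d(u_n(0))\to0$ by Theorem \ref{Profile}-$(ii)$, which is a contradiction.
\end{proof}

\section{A localized virial estimate in $L^2$}\label{SecVir}
In this section $N\geq1$ is arbitrary. We begin with the linear estimate on which the paper rests. Let $\cY$ be the space with norm $\|\langle y\rangle^2v\|+\|\langle y\rangle\nabla v\|$, and note that $\cY\subset H^1\subset L^{p+1}$.

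\begin{lemma}\label{Vir}
There exist $\mu>0$ and a bounded complex linear operator $A:L^2\to\cY$, skew-adjoint on $L^2$, with the following properties. The quadratic form $(A\e,L\e)$ extends from the Schwartz class to a bounded form on $L^2$, and
$$
\cB(\e):=\|\e\|^2+(A\e,L\e)-(V\e,\e)-\tfrac12(V_1\e,\e)\geq\mu\|\e\|^2-C(\e,Q)^2
$$
for all $\e\in L^2$ satisfying \eqref{orth}.
\end{lemma}
\begin{proof}
Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0<h<1$ define
$$
\chi(y)=\chi_0\big(h^3\log(h|y|)\big),\qquad W=\chi y,\qquad A_0=W\cdot\nabla+\tfrac12\operatorname{div}W,\qquad T=(1-h^2\Delta)^{-1/2}
$$
and $A=TA_0T$. This operator is skew-adjoint, and it maps $L^2$ to $\cY$ because $\chi$ has compact support. We have $\chi=1$ for $|y|\leq1/h$ and $|y|^j|\nabla^j\chi|\lesssim h^3$ for $1\leq j\leq3$.

Let $w=T\e$, so that $\|w\|\leq\|\e\|$ and $\|\nabla w\|\leq h^{-1}\|\e\|$. Integration by parts gives
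$$
(A\e,L\e)=\sum_{j,l}\operatorname{Re}\int\partial_jW_l\,\partial_lw\,\partial_j\bar w-\frac14\int\Delta\operatorname{div}W\,|w|^2+\frac12(\chi V_1w,w)-(A_0w,[T,V]\e).
$$
The first two terms add up to $\int\chi|\nabla w|^2+O(h\|\e\|^2)$. For the last one we use the decay of the potential. Recall that $T$ is the convolution with $h^{-N}k(\cdot/h)$, where $k\geq0$ and $\int ke^{|y|/2}<\infty$. For some $0<\theta\leq1/4$ we have
$$
|Q^{p-1}(y)-Q^{p-1}(y')|\lesssim e^{-\theta|y|}\,|y-y'|\,e^{\theta|y-y'|},
$$
so Young's inequality implies $\|e^{\theta|y|}[T,V]\e\|\lesssim h\|\e\|$. Since $|A_0w|\lesssim\chi|y||\nabla w|+|w|$, we arrive at
\begin{equation}\label{comm}
(A\e,L\e)=\int\chi|\nabla w|^2+\frac12(\chi V_1w,w)+O\Big(h\int\chi|\nabla w|^2+h\|\e\|^2\Big).
\end{equation}
In particular, this form is bounded on $L^2$ for each fixed $h$.

We claim that, for some $h$, the infimum of $\cB$ on the unit sphere of $X$ is positive. If not, there are $h_n\to0$ and $\e_n\in X$ with $\|\e_n\|=1$ and $\limsup_n\cB_n(\e_n)\leq0$, where the index $n$ refers to $h=h_n$. By \eqref{comm}, $\int\chi_n|\nabla w_n|^2$ is bounded. Passing to a subsequence, $\e_n$ and $w_n$ converge weakly in $L^2$ to the same limit $\e\in X\cap H^1$, and $w_n\to\e$ in $L^2_{loc}$. For $\varphi\in C_c^\infty$ we write
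$$
\varphi\e_n-\varphi w_n=(T_n^{-1}-1)(\varphi w_n)+[\varphi,T_n^{-1}]w_n.
$$
The symbol of $T_n^{-1}$ equals $1$ at the origin and has Lipschitz constant $h_n$. Hence the right hand side has $L^2$ norm at most $h_n\|\nabla(\varphi w_n)\|+C_\varphi h_n$, and $\e_n\to\e$ in $L^2_{loc}$ as well. As $V$ and $V_1$ vanish at infinity, all potential terms converge and those containing $V_1$ cancel. We obtain
$$
0\geq1+\|\nabla\e\|^2-(V\e,\e)=(1-\|\e\|^2)+(L\e,\e).
$$
Since $\|\e\|\leq1$, inequality \eqref{coer} forces both $\|\e\|=1$ and $\e=0$. This proves the claim, and we fix such an $h$.

Finally, choose $\varphi_0$ satisfying \eqref{orth} and $(\varphi_0,Q)=1$. If $\e$ satisfies \eqref{orth}, then $\e-(\e,Q)\varphi_0\in X$, and the lemma follows from the boundedness of $\cB$.
\end{proof}

Next, we decompose a solution which is close to the orbit of $Q$.
\begin{lemma}\label{Mod}
There exist $\alpha_1,C_1>0$ such that every $v$ with $d(v)<\alpha_1$ can be written in a unique way as $v=g(Q+\e)$, where $g\in\cG$, $\e$ satisfies \eqref{orth} and $\|\e\|\leq C_1\alpha_1$. We have $d(v)\leq\|\e\|\leq C_1d(v)$. If $\|v-Q\|<\alpha_1$, the parameters of $g$ differ from those of the identity by $O(\|v-Q\|)$. Along a solution of \eqref{PVI}, the parameters are locally absolutely continuous in time.
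\end{lemma}
\begin{proof}
We must solve $(v,g(iZ))=(Q,iZ)$ for $Z\in\cZ_0$. The derivatives of $gQ$ at the identity are nonzero multiples of $iQ$, $\partial_jQ$, $iy_jQ$, $\Lambda Q$ and $i|y|^2Q$. By \eqref{prod} and parity, the Jacobian at $v=Q$ is triangular, in a suitable order, with nonzero diagonal. The implicit function theorem gives existence, local uniqueness and the bounds for $v$ near $Q$, and the action of $\cG$ transports them along the orbit.

For uniqueness it remains to see that $g$ is near the identity when $\|gQ-Q\|$ is small. Comparing moduli shows that $(z,\lambda)$ is near $(0,1)$. Next, $(\xi,b)$ is bounded, since otherwise oscillation would make $(gQ,Q)$ small. The claim follows by compactness, as only the identity fixes $Q$.

The equations above are also smooth in $v\in H^{-2}$, and solutions of \eqref{PVI} are locally absolutely continuous with values in $H^{-2}$. This gives the last assertion.
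\end{proof}

Given a path $g(t)$ in $\cG$, we introduce the rescaled time $\tau$ by $d\tau=dt/\lambda^2$ and write $'=d/d\tau$. A direct computation from \eqref{group} shows that $f(gv)=\lambda^{-2}gf(v)$ and
\begin{equation}\label{conj}
(i\partial_t+\Delta)(gv)=\lambda^{-2}g\,(iv'+\Delta v-v-\cM v),
\end{equation}
where $\cM=im_1\Lambda+im_2\cdot\nabla+m_3+m_4\cdot y+\frac{m_5}{4}|y|^2$ and
\begin{equation}\label{ms}
\begin{gathered}
m_1=\frac{\lambda'}{\lambda}-b,\qquad m_2=\frac{z'}{\lambda}-2\lambda\xi,\qquad m_3=\gamma'-\xi\cdot z'+\lambda^2|\xi|^2-1,\\
m_4=\lambda\xi'-\frac b2m_2,\qquad m_5=b'-b^2-2bm_1.
\end{gathered}
\end{equation}
The operator $\cM$ is symmetric and maps $\cY$ to $L^2$ with norm $O(|m|)$, where $m=(m_1,\dots,m_5)$.

Let $\alpha_0\in(0,\alpha_1)$ be a small constant, which will be reduced finitely many times. We shall work under the following assumption.
\begin{itemize}
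\item[(H)] $u$ is a solution on an open interval $I$, with $\eta=M[Q]-M[u]\geq0$ and $d(u(t))\leq\alpha$ on $I$, where $0<\alpha\leq\alpha_0$.
\end{itemize}
We write $u=g(Q+\e)$ as in Lemma \ref{Mod}, denote by $\cJ$ the range of $\tau$ on $I$, and set
$$
\delta(\tau)=\|\e(\tau)\|^2,\qquad\zeta(\tau)=\int|\e(\tau)|^{p+1}\,dy.
$$
No bound on $b$, $\xi$ or $\lambda$ is assumed. Mass conservation gives
\begin{equation}\label{mass}
-2(\e,Q)=\eta+\delta,\qquad\text{so that}\qquad\eta\lesssim\sqrt\delta\lesssim\alpha,
\end{equation}
and \eqref{conj} gives
\begin{equation}\label{eq}
i\e'=L\e+\cM(Q+\e)-R(\e).
\end{equation}

\begin{lemma}\label{Unit}
Assume (H). If $J\subset\cJ$ is an interval of length at most one and $\tau_0\in J$, then
$$
\sup_J\delta\lesssim\delta(\tau_0)\qquad\text{and}\qquad\int_J\zeta\,d\tau\lesssim\delta(\tau_0)^{\frac{p+1}{2}}.
$$
\end{lemma}
\begin{proof}
Let $t_0$ correspond to $\tau_0$, and let the subscript $0$ indicate the parameters at this time. Consider the path $g^0(t)$ with parameters
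$$
\lambda^0=\lambda_0+\frac{b_0}{\lambda_0}(t-t_0),\quad b^0=\frac{b_0}{\lambda_0}\lambda^0,\quad\xi^0=\xi_0,\quad z^0=z_0+2\xi_0(t-t_0),\quad\gamma^0=\gamma_0+|\xi_0|^2(t-t_0),
$$
defined while $\lambda^0>0$, and its rescaled time $s=\int_{t_0}^t(\lambda^0)^{-2}$. For this path $\cM=-1$. By \eqref{conj}, $v(s)=g^0(t)^{-1}u(t)$ solves \eqref{PVI} with $v(0)=Q+\e(\tau_0)$. The Lipschitz dependence on the data, which follows from the Strichartz estimates, yields
$$
\|v-e^{is}Q\|_{L^\infty_sL^2_y}+\|v-e^{is}Q\|_{L^{p+1}_{s,y}}\lesssim\sqrt{\delta(\tau_0)}
$$
on the part of $[-2,2]$ where $v$ is defined. By the uniqueness in Lemma \ref{Mod}, $e^{-is}v(s)=\tilde g(s)(Q+\e)$ with the same $\e$ as for $u(t)$, and $\tilde g$ is within $O(\sqrt{\delta(\tau_0)})$ of the identity. Therefore
$$
\delta\lesssim\delta(\tau_0),\qquad\|\e\|_{L^{p+1}}\lesssim\|v-e^{is}Q\|_{L^{p+1}}+\sqrt{\delta(\tau_0)},\qquad\frac23\leq\frac{d\tau}{ds}\leq\frac32.
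$$
Now $|s|\to\infty$ if $\lambda^0\to0$, and $|s|$ cannot reach $2$ while $|\tau-\tau_0|\leq1$. Hence these estimates hold on all of $J$.
\end{proof}

We can now state the virial estimate. Define $\cA(\tau)=-\frac12(iA\e,\e)$, so that $|\cA|\lesssim\delta$.
\begin{prop}\label{Virial}
Assume (H). There exists $c_0>0$ such that, almost everywhere on $\cJ$,
\begin{equation}\label{mest}
|m|\lesssim\eta+\delta+\zeta,\qquad|m_1|+|m_5-\sigma\eta|\lesssim\delta+\zeta
\end{equation}
and
\begin{equation}\label{key}
m_5+\sigma\cA'\geq\sigma\eta-C\eta^2+c_0\delta-C\zeta.
\end{equation}
\end{prop}
\begin{proof}
We pair \eqref{eq} with $Z\in\cZ_0$. The time derivative drops out by \eqref{orth}, and
$$
(\cM Q,Z)=-(\e,LZ)-(\e,\cM Z)+(R(\e),Z).
$$
By \eqref{ker} and \eqref{orth}, the term $(\e,LZ)$ vanishes unless $Z=\Lambda Q$. In that case it equals $\eta+\delta$, by \eqref{mass}. For $Z=i|y|^2Q$, $iy_jQ$ and $\partial_jQ$, the left hand side is a nonzero multiple of $m_1$, $m_{2,j}$ and $m_{4,j}$, respectively. For $Z=\rho$ it is $\frac12\|yQ\|^2m_3+\frac14(|y|^2Q,\rho)m_5$. For $Z=\Lambda Q$ the identity reads
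\begin{equation}\label{m5}
\sigma^{-1}m_5=\eta+\delta+(\e,\cM\Lambda Q)-(R(\e),\Lambda Q).
\end{equation}
From \eqref{R1} we get $|m|\lesssim\eta+\delta+\zeta+|m|\sqrt\delta$, which proves the first bound in \eqref{mest}. It implies
\begin{equation}\label{mdelta}
|m|\sqrt\delta\lesssim\eta\sqrt\delta+\alpha(\delta+\zeta)\lesssim\delta+\zeta,
\end{equation}
and the second bound follows.

Next, equation \eqref{eq} gives
\begin{equation}\label{Aprime}
\cA'=(A\e,L\e)+(\cM A\e,Q+\e)-(A\e,R(\e)).
\end{equation}
To justify this on a compact time interval, approximate $f(u)$ in $L^{(p+1)/p}_{t,x}$ by test functions $F_n$, and solve $i\partial_tu_n+\Delta u_n+F_n=0$ with Schwartz data converging to that of $u$. Keeping the same path $g$, put $\e_n=g^{-1}u_n-Q$. Then $\e_n$ takes values in the Schwartz class and solves \eqref{eq} with $R(\e)$ replaced by $R_n=\lambda^2g^{-1}F_n-Q^p-V\e_n$. By the Strichartz estimates, $\e_n\to\e$ in $L^\infty_\tau L^2_y\cap L^{p+1}_{\tau,y}$ and $R_n\to R(\e)$ in $L^{(p+1)/p}_{\tau,y}$. Lemma \ref{Vir} allows us to pass to the limit in the integrated form of \eqref{Aprime}.

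By Lemma \ref{Taylor} and $\|A\e\|_{L^{p+1}}\lesssim\sqrt\delta$, the last term in \eqref{Aprime} is bounded by $C\nu\delta+C_\nu(\delta^{(p+1)/2}+\zeta)$. Adding \eqref{m5} and \eqref{Aprime}, and using \eqref{R2}, we find
$$
\sigma^{-1}m_5+\cA'\geq\eta+\cB(\e)-C|m|\sqrt\delta-C\nu\delta-C_\nu\big(\delta^{\frac{p+1}{2}}+\zeta\big).
$$
Here $\cB(\e)\geq\mu\delta-C(\eta+\delta)^2$, by Lemma \ref{Vir} and \eqref{mass}. We use the first inequality in \eqref{mdelta} and $\eta\sqrt\delta\leq\nu\delta+\nu^{-1}\eta^2$. Choosing first $\nu$ and then $\alpha_0$ small, we obtain \eqref{key}.
\end{proof}

\section{Sharp bounds for the scattering norm}\label{SecSharp}
The parameter $b$ is finite on $\cJ$, while it solves a Riccati equation driven by $m_5$. As in Sturm's comparison theorem, this leads to an inequality for test functions.
\begin{lemma}\label{Sturm}
Assume (H). Let $J\subset\cJ$ be a compact interval with $|J|\geq1$, and let $\psi$ be a real Lipschitz function on $J$ which vanishes at the endpoints. Then
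\begin{equation}\label{hardy}
\int_J\Big(\sigma\eta-C\eta^2+\frac{c_0}{2}\delta\Big)\psi^2\,d\tau\leq\int_J(\psi')^2\,d\tau+C\|\psi'\|_{L^\infty}^2\int_J\delta\,d\tau.
\end{equation}
\end{lemma}
\begin{proof}
Put $\ell=\|\psi'\|_{L^\infty}$, $D=\int_J\delta\psi^2$ and $D_0=\int_J\delta$. Split $J$ into intervals of length between $1/2$ and $1$. Applying Lemma \ref{Unit} on each of them, we get
\begin{equation}\label{zeta}
\int_J\zeta\psi^2\lesssim\alpha^{p-1}(D+\ell^2D_0).
\end{equation}
Let $\bar m$ be equal, on each of these intervals, to the mean value of $m_1$. Let $q$ be the primitive of $m_1-\bar m$ which vanishes at their endpoints. By \eqref{mest} and Lemma \ref{Unit}, we have $|\bar m|+|q|\lesssim\delta$ on $J$.

Since $b'=b^2+2bm_1+m_5$, completing the square in $b\psi$ gives
\begin{align*}
0=\int_J(e^{-2q}b\psi^2)'&=\int_Je^{-2q}\left(b^2\psi^2+2b\psi(\psi'+\bar m\psi)+m_5\psi^2\right)\\
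&\geq\int_Je^{-2q}\left(m_5\psi^2-(\psi'+\bar m\psi)^2\right).
\end{align*}
We have $e^{-2q}=1+O(\delta)$ and $\delta|m_5|\lesssim\alpha\delta+\zeta$. Also $\int_J\delta|\psi\psi'|\leq\ell\sqrt{DD_0}$. Hence
$$
\int_Jm_5\psi^2\leq\int_J(\psi')^2+C\Big(\ell^2D_0+\ell\sqrt{DD_0}+\alpha D+\int_J\zeta\psi^2\Big).
$$
Moreover $|\int_J\cA'\psi^2|=2|\int_J\cA\psi\psi'|\lesssim\ell\sqrt{DD_0}$. We multiply \eqref{key} by $\psi^2$, integrate, and insert these bounds and \eqref{zeta}. For small $\alpha_0$, Young's inequality bounds the error terms by $\frac{c_0}{2}D+C\ell^2D_0$, which proves \eqref{hardy}.
\end{proof}

We deduce the upper bound for solutions near the orbit, in any dimension. Let $c_*=c_0/(2\sigma)$, and let $S_I[u]$ be the integral defining $S[u]$, restricted to $I$.
\begin{prop}\label{Life}
Assume (H) and suppose that $\Omega=\eta+c_*\inf_Id(u(t))^2$ is positive. Then
\begin{equation}\label{life}
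|\cJ|\leq\frac{\pi}{\sqrt{\sigma\Omega}}+C\sqrt\alpha\qquad\text{and}\qquad\Big|S_I[u]-|\cJ|\int Q^{p+1}\,dy\Big|\lesssim\sqrt\alpha.
\end{equation}
In particular, $S_I[u]\leq\kappa_N\Omega^{-1/2}+C\sqrt\alpha$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{total}
\int_{\cJ}(\delta+\zeta)\,d\tau\lesssim\alpha.
\end{equation}
By Lemma \ref{Unit}, it suffices to bound $D_0=\int_J\delta$ for compact intervals $J\subset\cJ$ with $|J|\geq1$. Take $\psi=\min\{1,\alpha\operatorname{dist}(\tau,\partial J)\}$ in \eqref{hardy}, and note that $\sigma\eta-C\eta^2\geq0$. The set where $\psi\neq1$ has measure at most $2/\alpha$, and $\delta\lesssim\alpha^2$. Thus $D_0\lesssim\alpha+\alpha^2D_0$, and \eqref{total} follows.

Now let $J=[\tau_1,\tau_2]$ and $\psi=\sin(\pi(\tau-\tau_1)/|J|)$. Since $\delta\geq d(u(t))^2$, the bracket in \eqref{hardy} is at least $\omega^2:=\sigma\Omega-C\Omega^2$. This number is positive and small, because $\Omega\lesssim\alpha$. We obtain
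$$
\omega^2|J|^2\leq\pi^2\Big(1+\frac{C\alpha}{|J|}\Big).
$$
If $|J|\geq\pi/\omega$, this gives $|J|\leq\pi/\omega+C\alpha$. As $\pi/\omega\leq\pi(\sigma\Omega)^{-1/2}+C\sqrt\Omega$, the first estimate in \eqref{life} is proved. It implies $\eta|\cJ|\lesssim\sqrt\alpha$.

For the second one, a change of variables gives
$$
S_I[u]=\int_{\cJ}\int|Q+\e|^{p+1}\,dy\,d\tau=\int_{\cJ}\Big(\int Q^{p+1}\,dy+(p+1)(\e,Q^p)+O(\delta+\zeta)\Big)d\tau.
$$
The linear term is a derivative, up to a small error. Indeed, $LQ=(1-p)Q^p$, so \eqref{eq}, \eqref{R1} and \eqref{mest} yield
$$
(\e,iQ)'=(p-1)(\e,Q^p)+O(\eta+\delta+\zeta).
$$
We conclude from $|(\e,iQ)|\lesssim\alpha$, $\eta|\cJ|\lesssim\sqrt\alpha$ and \eqref{total}. The last claim follows from \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
There is nothing to prove if the bracket vanishes. If $d(u(t))\leq\alpha_0$ on the whole lifespan, we apply Proposition \ref{Life}. Otherwise $S[u]\leq C_{\alpha_0}$, by Corollary \ref{Away}.
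\end{proof}

The lower bound is provided by a family of solutions for which $\e$ does not depend on time.
\begin{lemma}\label{Lens}
Let $N\geq1$. For every small $\omega>0$ there is a global solution of \eqref{PVI} with
$$
M[u]=M[Q]-\frac{\omega^2}{\sigma}+O(\omega^4)\qquad\text{and}\qquad S[u]=\frac\pi\omega\int Q^{p+1}\,dy+O(\omega).
$$
\end{lemma}
\begin{proof}
We look for a real radial solution $Q_\omega=Q+\varphi$ of
$$
-\Delta Q_\omega+Q_\omega+\frac{\omega^2}{4}|y|^2Q_\omega=f(Q_\omega),
$$
that is, of
\begin{equation}\label{phi}
\Big(L+\frac{\omega^2}{4}|y|^2\Big)\varphi=-\frac{\omega^2}{4}|y|^2Q+R(\varphi).
\end{equation}
Let $H_\omega$ be the space of real radial functions with norm $\|\varphi\|_\omega^2=\|\varphi\|_{H^1}^2+\frac{\omega^2}{4}\|y\varphi\|^2$. The operator $L_\omega$ on the left of \eqref{phi} is a compact perturbation of the Riesz isomorphism $H_\omega\to H_\omega^*$. We claim that it has a uniformly bounded inverse for small $\omega$. Otherwise there are $\omega_n\to0$ and $\|\varphi_n\|_{\omega_n}=1$ with $\|L_{\omega_n}\varphi_n\|_{H_{\omega_n}^*}\to0$. Any weak $H^1$ limit of $\varphi_n$ is a real radial element of the kernel of $L$, hence is zero. Then $(V\varphi_n,\varphi_n)\to0$ and $(L_{\omega_n}\varphi_n,\varphi_n)\to1$, a contradiction.

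The map $R:H^1\to H^{-1}$ is $C^1$, with $R(0)=0$ and $R'(0)=0$. The contraction principle therefore gives a solution of \eqref{phi} with $\|\varphi\|_\omega\lesssim\omega^2$. Pairing \eqref{phi} with $\Lambda Q$ and using \eqref{ker}, \eqref{prod} and \eqref{R1}, we get $-2(\varphi,Q)=\omega^2/\sigma+O(\omega^4)$. Hence
$$
M[Q_\omega]=M[Q]-\frac{\omega^2}{\sigma}+O(\omega^4),\qquad\int|Q_\omega|^{p+1}=\int Q^{p+1}+O(\omega^2).
$$
Finally, let $u(t)=g(t)Q_\omega$, with
$$
\lambda=\sqrt{1+\omega^2t^2},\qquad b=\omega^2t,\qquad\gamma=\tau=\omega^{-1}\arctan(\omega t),\qquad z=\xi=0.
$$
By \eqref{ms}, $\cM=\frac{\omega^2}{4}|y|^2$, so \eqref{conj} shows that $u$ solves \eqref{PVI}. The range of $\tau$ has length $\pi/\omega$, and thus $S[u]=\frac\pi\omega\int|Q_\omega|^{p+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
In Lemma \ref{Lens} take $\omega^2=\sigma\eta+C\eta^2$, with $C$ so large that $M[u]\leq M[Q]-\eta$ for small $\eta$. By \eqref{kappa},
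\begin{equation}\label{lower}
\cS(\eta)\geq\kappa_N\eta^{-1/2}-C\sqrt\eta,
\end{equation}
and this holds in every dimension.

Conversely, let $0<\alpha\leq\alpha_0$ and $M[u]\leq M[Q]-\eta$. Either $S[u]\leq C_\alpha$, by Corollary \ref{Away}, or $d(u(t))\leq\alpha$ for all $t$ and Proposition \ref{Life} applies with $\Omega\geq\eta$. Therefore
$$
\cS(\eta)\leq\max\left\{C_\alpha,\ \kappa_N\eta^{-1/2}+C\sqrt\alpha\right\}.
$$
Letting $\eta\to0$ and then $\alpha\to0$, and using \eqref{lower}, we complete the proof.
\end{proof}

\section{Extremizing sequences}\label{SecExt}
To prove Theorem \ref{Thm3} we must propagate the smallness of $\e$ over rescaled times of order $\eta^{-1/2}$. For this we construct a quadratic form which is conserved by the linearized flow and is finite on $L^2$.

Let $\cZ$ be the real span of $\cZ_0$ and $iQ$. By \eqref{ker} it is invariant under $iL$, and $X$ is the orthogonal complement of $i\cZ$. By \eqref{prod} the form $(Z,i\tilde Z)$ is nondegenerate on $\cZ$, so $L^2=X\oplus\cZ$. Let $P$ be the projection onto $X$ along $\cZ$. It commutes with $iL$, and both $1-P$ and $1-P^*$ have finite rank and take values in the Schwartz class.

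\begin{lemma}\label{Bog}
There exists a bounded real linear operator $K:L^2\to\cY$, symmetric on $L^2$, such that
\begin{itemize}
\item[(i)] $(1+K)Z=0$ for all $Z\in\cZ$;
\item[(ii)] $((1+K)\e,iL\e)=0$ for all $\e\in H^2$;
\item[(iii)] $\cN(\e):=((1+K)\e,\e)\gtrsim\|P\e\|^2$ for all $\e\in L^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $s\in\R$ and $\e\in L^2$. By \eqref{coer} and the Lax-Milgram theorem, there is a unique $r_s=r_s(\e)\in X\cap H^1$ such that
\begin{equation}\label{res}
(L+is)r_s=iP\e
\end{equation}
holds when tested against $X\cap H^1$, and $\|r_s\|_{H^1}\lesssim\|\e\|$ uniformly in $s$. Both sides of \eqref{res} vanish on $\cZ$, so the equation holds in $H^{-1}$. With $G_s=(1-\Delta+is)^{-1}$ it reads
\begin{equation}\label{res2}
r_s=G_s(iP\e)+G_sVr_s.
\end{equation}
Thus $r_s\in H^2$ and $\|r_s\|\lesssim\langle s\rangle^{-1}\|\e\|$. The symbol of $G_s$ and the decay of $V$ give $\|G_sV\|_{L^2\to\cY}\lesssim\langle s\rangle^{-1/2}$. Hence
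$$
K_0\e=-\frac i\pi\int_\R G_sVr_s\,ds
$$
converges absolutely in $\cY$. We define $K=P^*P-1+P^*K_0$, which maps $L^2$ to $\cY$ and satisfies $(i)$.

Write $\tilde r_s=r_s(\tilde\e)$. By \eqref{res},
$$
(iP\tilde\e,r_s)=((L-is)\tilde r_{-s},r_s)=(\tilde r_{-s},iP\e).
$$
The form $(iP\tilde\e,G_s(iP\e))$ has the same symmetry, since $G_s^*=G_{-s}$. Subtracting and integrating in $s$, we see from \eqref{res2} that $K$ is symmetric.

Since $\int_\R a(a^2+s^2)^{-1}ds=\pi$ for $a>0$, Plancherel's theorem gives
\begin{equation}\label{planch}
\int_\R(iP\e,G_s(iP\e))\,ds=\int_\R\|G_s(iP\e)\|_{H^1}^2\,ds=\pi\|P\e\|^2.
\end{equation}
Together with \eqref{res} and \eqref{res2}, this shows that
$$
\cN(\e)=\frac1\pi\int_\R(iP\e,r_s)\,ds=\frac1\pi\int_\R(Lr_s,r_s)\,ds.
$$
Equation \eqref{res} means that $r_s=(s-iL)^{-1}P\e$ in $X$, so $r_s(iL\e)=iLr_s(\e)$. Polarizing the last formula and using $(Lr_s,iLr_s)=0$, we get $(ii)$. Finally, $\|G_s(iP\e)\|_{H^1}\lesssim\|r_s\|_{H^1}$ by \eqref{res2}, so $(iii)$ follows from \eqref{coer} and \eqref{planch}.
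\end{proof}

\begin{lemma}\label{Persist}
Let $N\leq4$ and assume (H) with $\eta>0$. There exists $c>0$ such that $\delta(\tau)\lesssim\delta(\tau_0)$ for all $\tau,\tau_0\in\cJ$ with $|\tau-\tau_0|\leq c\,\delta(\tau_0)^{-1/2}$.
\end{lemma}
\begin{proof}
Observe that $i\cM Q\in\cZ$ and that $\cM$ is symmetric. By \eqref{eq}, Lemma \ref{Bog} and the approximation used for \eqref{Aprime},
$$
\frac12\cN(\e)'=(i\cM K\e,\e)+((1+K)\e,iR(\e)).
$$
Since $p\geq2$, we have $|R(\e)|\lesssim Q^{p-2}|\e|^2+|\e|^p$. H\"older's inequality gives
$$
|\cN(\e)'|\lesssim|m|\delta+\big(\sqrt\delta+\|\e\|_{L^{p+1}}\big)\big(\|\e\|_{L^{p+1}}^2+\|\e\|_{L^{p+1}}^p\big).
$$
By \eqref{mest}, \eqref{mass}, Lemma \ref{Unit} and $p+1\geq3$, the integral of the right hand side over an interval of length at most one is $O(\sup\delta^{3/2})$. On the other hand, \eqref{orth} and \eqref{mass} imply $\|\e-P\e\|\lesssim\eta+\delta$. Hence $\delta\lesssim\cN(\e)+\eta^2$, and $\eta^2\lesssim\delta(\tau_0)$. If $\bar\delta$ is the supremum of $\delta$ between $\tau_0$ and $\tau$, we conclude that
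$$
\bar\delta\lesssim\delta(\tau_0)+(1+|\tau-\tau_0|)\,\bar\delta^{3/2}.
$$
For small $c$ and $\alpha_0$, a continuity argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
The solutions $u_n$ are global, by Theorem \ref{Dodson}. Each of $(i)$ and $(ii)$ provides times $t_n$ with $d_n:=d(u_n(t_n))=o(\sqrt{\eta_n})$. For $(i)$ this follows from Theorem \ref{Thm2}. For large $n$, let $I_n$ be the largest open interval containing $t_n$ on which $d(u_n(t))<\alpha_0$. By Proposition \ref{Life}, its rescaled length is $O(\eta_n^{-1/2})=o(1/d_n)$. Lemma \ref{Persist} then gives $d(u_n(t))\lesssim d_n$ on $I_n$. By continuity $I_n=\R$, and $(iii)$ holds.

Since $(iii)$ clearly implies $(ii)$, it remains to show that it implies $(i)$. We drop the index $n$. Now (H) holds on $\R$ with $\alpha=o(\sqrt\eta)$. By Proposition \ref{Life}, it is enough to prove that $\omega|\cJ|\geq\pi-o(1)$, where $\omega=\sqrt{\sigma\eta}$. We know that $|\cJ|\lesssim1/\omega$, so \eqref{mest} and Lemma \ref{Unit} give
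\begin{equation}\label{small}
\int_{\cJ}\big(|m_1|+|m_5-\omega^2|\big)\,d\tau\lesssim\alpha^2(1+|\cJ|)=o(\omega).
\end{equation}
The interval $\cJ$ is bounded, whereas $t=\int\lambda^2d\tau$ covers $\R$. Thus $\lambda$ is unbounded near both ends of $\cJ$. As $\lambda'/\lambda=b+m_1$ and $m_1$ is integrable, $b$ is unbounded from above near the right end and from below near the left end. The angle $\vartheta=\arctan(b/\omega)$ therefore has oscillation $\pi$ on $\cJ$. By \eqref{ms},
$$
\vartheta'=\frac{\omega(b^2+m_5+2bm_1)}{b^2+\omega^2}=\omega+O\Big(\frac{|m_5-\omega^2|}{\omega}+|m_1|\Big).
$$
Integrating and using \eqref{small}, we obtain $\pi\leq\omega|\cJ|+o(1)$, as required.
\end{proof}

\end{document}
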